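\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\p}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}\newcommand{\fz}{\mathfrak z}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\el}{\mathrm{ell}}
\DeclareMathOperator{\EP}{EP}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Kos}{Kos}
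\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Euler-Poincar\'e characteristics and elliptic integrals for real reductive symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a symmetric subgroup of a real reductive group $G$. We express the Euler-Poincar\'e characteristic over $H$ of a Harish-Chandra module for $G$, with finite dimensional coefficients, as a finite sum of elliptic integrals of characters. For algebraic groups we prove that the $\Ext$ groups involved are the same, in every degree, for the module and for its Casselman-Wallach globalization. In the group case we obtain the equality of the Euler-Poincar\'e, Dirac and elliptic pairings, and Euler-Poincar\'e functions with the expected orbital integrals. No condition is imposed there on the rank, on the infinitesimal character or on the action of the component group.
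\end{abstract}
\maketitle

\section{Introduction}

This paper extends to all reductive symmetric spaces the relation between $\Ext$ groups and elliptic values of characters. We begin with what is known for groups. Let $G$ be a real reductive group, $K$ a maximal compact subgroup and $\g=\fk\oplus\p$ the Cartan decomposition. Harish-Chandra modules will always have finite length. Two of them, with characters $\theta_X$ and $\theta_Y$, can be paired by
\[
\EP(X,Y)=\sum_i(-1)^i\dim\Ext^i_{\g,K}(X,Y),\qquad
\langle X,Y\rangle_\el=\int_K\theta_X(k^{-1})\theta_Y(k)\det(1-k|\p)\,dk .
\]
Renard \cite{R}, following the $p$-adic work of Schneider and Stuhler \cite{SS}, considered connected groups of equal rank and modules with infinitesimal character. He identified the elliptic pairing with the pairing of Dirac indices, and constructed index functions whose elliptic orbital integrals give the character. He conjectured that
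\begin{equation}\label{three}
\EP(X,Y)=\langle X,Y\rangle_{\rm Dir}=\langle X,Y\rangle_\el .
\end{equation}
The equality of the outer terms was proved by Huang, Mili\v ci\'c and Sun \cite{HMS} for groups in the Harish-Chandra class. Barbasch, Pand\v zi\'c and Trapa \cite{BPT} proved the conjecture independently, together with its twist by the Cartan involution.

Now let $\sigma$ be an involution of $G$ commuting with the Cartan involution, $H$ an open subgroup of $G^\sigma$, and $L=K\cap H$. For a finite dimensional $(\h,L)$-module $F$ with character $\chi_F$, put
\[
\EP_H(X,F)=\sum_i(-1)^i\dim\Ext^i_{\h,L}(X,F).
\]
The pairing above is the case of the diagonal in $G\times G$. Prasad \cite{P} and Wan \cite{W1} conjecture that such numbers, taken for smooth representations, are given by integrals of the character and of its germs at singular elements. Wan \cite{W2} proved a formula of this kind for multiplicities of $K$-types, and Beuzart-Plessis \cite{BP} proved one for discrete series of $p$-adic Galois pairs. Kitagawa \cite{Ki} and Li \cite{Li} established finiteness theorems for the algebraic $\Ext$ groups.

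Our main result is a formula valid for every symmetric pair. Let $V=\{v\in\p:\sigma v=-v\}$ and let $\fa\subset V$ be an abelian subspace. We use the following notation.
\begin{itemize}
\item $L_\fa$ is the centralizer of $\fa$ in $L$, and $W(\fa)=N_L(\fa)/L_\fa$.
\item $V_\fa\subset\p_\fa$ are the orthogonal complements of $\fa$ in its centralizers in $V$ and in $\p$.
\item $L_\fa^\el=\{x\in L_\fa:\det(1-x|\p_\fa)\ne0\}$.
\item $\theta_{X,\fa}$ is the character of $\sum(-1)^iH_i(\fn,X)$, where $\fn$ is the sum of the negative eigenspaces in $\g$ of a generic element of $\fa$. In particular $\theta_{X,0}=\theta_X$.
\end{itemize}
Theorem \ref{main} states that, for all $X$ and $F$,
\begin{equation}\label{formula}
\EP_H(X,F)=\sum_{\fa}\frac1{|W(\fa)|}\ \mathrm{p.v.}\!\int_{L_\fa^\el}\theta_{X,\fa}(x)\,\chi_F(x^{-1})\det(1-x|\p_\fa\cap\h)\,dx .
\end{equation}
The sum runs over the finitely many $L$-conjugacy classes of $\fa$ with $L^\el_\fa\neq\emptyset$. The principal value is defined by inserting the factor $\det(1-x|V_\fa)/\det(1-rx|V_\fa)$ and letting $r\to1^-$.

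Our second result, Theorem \ref{comp}, says that for algebraic $G$ the $\Ext$ groups do not change when $X$ is replaced by its Casselman-Wallach globalization. Hence \eqref{formula} also holds for smooth representations. For symmetric pairs this answers the comparison question of Li \cite{Li}; see also \cite{AGKL}. In degree $0$ it is the automatic continuity theorem of \cite{vBD,BD}. The comparison for nilradicals, which we do not use, is the subject of \cite{XY}.

Sections 2 and 3 prove a multiplicity formula for modules supported on a nilpotent cone, and Section 4 deduces \eqref{formula}. Section 5 proves \eqref{three} and the theorem on orbital integrals without the hypotheses of \cite{R}. This includes twisting by any automorphism of finite order. Section 6 and the appendix prove the comparison theorem. We do not treat non-symmetric spherical subgroups, and we have not matched the constants and the regularization in \eqref{formula} with those of \cite{W1}.

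Several of our tools are borrowed. The passage to sheaves on the nilpotent cone follows Vogan \cite{V}. The Euler-Poincar\'e functions are a variant of those of Labesse \cite{La}, and we study them by the McKean-Singer argument. Resolutions by functions of moderate growth appear in the work of Bunke and Olbrich (see \cite{BO}), and the appendix is a Witten-type deformation.

\section{Nilpotent modules}

\subsection{Notation and structural facts}
Lie algebras are real, while modules, symmetric algebras and enveloping algebras are complex. Haar measures on compact groups have mass one. The group $G$ has finitely many components, and $G^0$ is reductive with semisimple part of finite center. We fix a form $B$ on $\g$, invariant under $G$, $\sigma$ and the Cartan involution, negative definite on $\fk$ and positive definite on $\p$.

A \emph{Cartan pair} $(L,V)$ consists of a reductive Lie algebra with a Cartan decomposition $\fl\oplus V$ and such a form $B$, and of a compact Lie group $L$ with Lie algebra $\fl$. The group acts by automorphisms preserving these data and extending the adjoint action. Both $(K,\p)$ and the pair $(L,V)$ of the introduction are examples. So are $(L_\fa,V_\fa)$ and $(Z_L(t),V^t)$ for $t\in L$.

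We identify $V$ with its dual. Let $\fc\subset V$ be maximal abelian, $d=\dim\fc$, and let $\cN(V)\subset V_\C$ be the zero set of $\Sym(V)^L_+$. We use the following results of Kostant and Rallis \cite{KR}.
\begin{enumerate}
\item[(K1)] $\cN(V)$ has pure codimension $d$ and meets $\fc_\C$ only in $0$. Every closed $L_\C$-orbit meets $\fc_\C$.
\item[(K2)] Let $L$ be connected. Then $\Sym(V)^L$ is a polynomial ring whose degrees $d_i$ have product $|W(\fc)|$, and $\Sym(V)$ is free over it. The quotient $\Sym(V)/(\Sym(V)^L_+)$ is the $L$-module induced from the trivial character of $L_\fc$.
\item[(K3)] The automorphisms of $\fl\oplus V$ preserving $\fl$, $V$ and $B$ permute the irreducible components of $\cN(V)$ transitively.
\end{enumerate}
If $(L',V')$ is a subpair, (K1) applied to the closed orbit in an $L'_\C$-orbit closure gives $\cN(V)\cap V'_\C=\cN(V')$.

A \emph{nilpotent module} is a finitely generated graded $L$-equivariant $\Sym(V)$-module $N=\bigoplus_{n\ge0}N_n$ supported on $\cN(V)$. By the syzygy theorem,
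\[
\ch_rN(x):=\sum_nr^n\tr(x|N_n)=\frac{P_N(x,r)}{\det(1-rx|V)}\qquad(0\le r<1),
\]
where $P_N$ is a polynomial in $r$ whose coefficients are virtual characters. For a subspace $U\subset V$, put $N|_U=\sum(-1)^i\Tor_i^{\Sym(U^\perp)}(N,\C)$. Its terms are finitely generated over $\Sym(U)$ and supported on $\cN(V)\cap U_\C$. The Koszul complex shows that, for $x$ preserving $U$,
\begin{equation}\label{res}
\ch_r(N|_U)(x)=P_N(x,r)/\det(1-rx|U).
\end{equation}

\begin{lemma}\label{div}
Let $\fa\subset V$ be abelian. On $L_\fa$, the polynomial $P_N(x,r)$ is divisible by $(1-r)^{\dim\fa}$. The value $P_{N,\fa}(x)$ of the quotient at $r=1$ vanishes unless $V_\fa^x=0$. Up to conjugacy, only finitely many $\fa$ admit an $x\in L_\fa$ with $V_\fa^x=0$.
\end{lemma}

\begin{proof}
By (K1), $N|_\fa$ is finite dimensional, so \eqref{res} gives the divisibility. If $x$ fixes $0\neq v\in V_\fa$, apply this to $\fa+\R v$.

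If $V_\fa^x=0$, then $\fa$ is maximal abelian in $V^x$, so $V^x$ determines it up to conjugacy. Finally $V^x$ is the fixed space of its pointwise stabilizer. This stabilizer is an isotropy group of $L$ in $V^{\dim V}$, and such groups form finitely many conjugacy classes.
\end{proof}

\subsection{Graded characters as distributions}
Put $r=e^{-s}$. A family of distributions $u_s$ \emph{has an expansion} if $u_s\sim\sum_{j\ge j_0}s^ju^{(j)}$ weakly as $s\to0^+$. Let $Q_s$ be a test function depending smoothly on $s\ge0$. By the Banach-Steinhaus theorem, $\langle u_s,Q_s\rangle$ then has the expansion obtained by formal multiplication, and its coefficients are continuous in $Q$.

\begin{lemma}\label{exp}
As a distribution on $L$, $\ch_rN$ is smooth in $r\in[0,1]$, and $\ch_1N$ is the character of $N$. The family $\det(1-rx|V)^{-1}$ has an expansion.
\end{lemma}

\begin{proof}
The highest weight vectors for $\fl$ in $\Sym(V)$ span a finitely generated algebra $R$, and those in $N$ span a finitely generated $R$-module \cite{Gr}. Filter this module with quotients that are shifts of domains $R/I$, graded by degree and weight. Each $I$ contains the $\fl$-invariants of positive degree, since these act nilpotently on $N$. So the weights of the nonzero homogeneous generators of $R/I$ satisfy no nontrivial relation with coefficients in $\mathbb N$, and they lie in an open half-space.

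It follows that $n\le C(1+|\lambda|)$ for every highest weight $\lambda$ of $N_n$. Since $\dim N_n$ grows polynomially, integration by parts with the Casimir operator shows that $\int\tr(x|N_n)\varphi(x)\,dx$ decreases rapidly in $n$ for smooth $\varphi$. This proves the first assertion.

By (K1), a homogeneous system of parameters $(f_i)$ of $\Sym(V)^L$ is a regular sequence in $\Sym(V)$. The second assertion follows from the first, applied to $N=\Sym(V)/(f_i)$, for which $P_N=\prod(1-r^{\deg f_i})$.
\end{proof}

\section{Multiplicities in nilpotent modules}

For a smooth invariant function $\varphi$ on $L$, put
\[
J_\fa(N,\varphi,r)=\frac1{|W(\fa)|}\int_{L_\fa}\frac{P_{N,\fa}(x)\,\varphi(x)}{\det(1-rx|V_\fa)}\,dx .
\]

\begin{prop}\label{key}
Each $J_\fa(N,\varphi,r)$ has a limit as $r\to1^-$. The sum of these limits over the conjugacy classes of abelian subspaces $\fa\subset V$ is $\langle\ch_1N,\varphi\rangle$.
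\end{prop}

\begin{proof}
We use induction on $\dim V$, the case $V=0$ being trivial. For $\fa\ne0$, regard $N|_{\fa\oplus V_\fa}$ as a virtual nilpotent module for $(L_\fa,V_\fa)$. Its polynomial is $P_N/(1-r)^{\dim\fa}$, so its term $J_0$ is $|W(\fa)|J_\fa$. Hence $J_\fa$ converges by induction. It remains to show that
\[
E_s(\varphi)=\langle\ch_rN,\varphi\rangle-\sum_\fa J_\fa(N,\varphi,r)
\]
tends to $0$, which also gives the convergence of $J_0$. By Lemma \ref{exp}, $E_s\sim\sum s^jE^{(j)}$, and we must prove that $E^{(j)}=0$ for $j\le0$. By a partition of unity, we may assume that $\varphi$ is supported near the conjugacy class of some $t\in L$.

\smallskip\noindent\emph{Descent.}
Put $L'=Z_L(t)$, $V'=V^t$ and $N'=N|_{V'}$, so that $P_{N'}=P_N$ on $L'$. Primes will refer to this pair. The $L_\fa$-classes contained in the class of $t$ are indexed by the finite set $L'\backslash\{g\in L:g^{-1}tg\in L_\fa\}/L_\fa$. Attach to $g$ the subspace $\fb=g\fa\subset V'$. Each $L'$-class of such subspaces arises from $|W(\fb)|/|W'(\fb)|$ double cosets. Integration over slices for the conjugation action gives
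\[
\sum_\fa J_\fa=\sum_{\fb}\frac1{|W'(\fb)|}\int\frac{P_{N',\fb}(x)\,\varphi(x)\det(1-x|\fl_\fb/\fl'_\fb)}{\det(1-rx|V_\fb)}\,dx .
\]
Here $\fb$ runs over the $L'$-classes of abelian subspaces of $V'$, and $x$ over a neighbourhood of $t$ in $L'_\fb$. Near $t$, define
\[
\varphi'(x)=\varphi(x)\frac{\det(1-x|\fl/\fl')}{\det(1-x|V/V')},\qquad
h_\fb(x,r)=\frac{\det(1-x|V_\fb/V'_\fb)}{\det(1-rx|V_\fb/V'_\fb)},
\]
and extend $\varphi'$ by zero. Bracketing with a generic element of $\fb$ is an $L_\fb$-isomorphism $\fl/\fl_\fb\simeq V/(\fb\oplus V_\fb)$. Therefore the term indexed by $\fb$ equals $J'_\fb(N',\varphi'h_\fb,r)$. In the same way $\langle\ch_rN,\varphi\rangle=\langle\ch_rN',\varphi'h_0\rangle$.

Suppose that $V'\ne V$. By induction all the distributions involved converge, and $h_\fb\to1$ in $C^\infty$ near $t$. So $\lim E_s(\varphi)=\lim E'_s(\varphi')=0$. We have shown that, for any pair with the given $\dim V$, the $E^{(j)}$ with $j\le0$ are supported on the kernel $Z$ of $L\to\mathrm O(V)$.

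Suppose now that $t\in Z$. Then $h_\fb=1$, so we may replace $L$ by $L'$ and assume that $t$ is central. Decomposing $N$ into eigenspaces of $t$ and translating, we may assume that $t=1$. The measure $dx/|W(\fa)|$ is the restriction of the Haar measure of $N_L(\fa)$. Hence, for $\varphi$ supported near $1$, replacing $L$ by $L^0$ multiplies $E_s(\varphi)$ by $[L:L^0]$. So we may also assume that $L$ is connected.

\smallskip\noindent\emph{Scaling.}
Write $\fl=\fz\oplus\fl_1$, with $\fz$ the Lie algebra of $Z$ and $\fl_1$ the orthogonal ideal, and accordingly $Y=Y_0+Y_1$. We recall a fact on multidegrees \cite[Chapter 8]{MS}. If a finitely generated module, equivariant under a torus containing the dilations, has support of codimension at least $d$, then the numerator of its Hilbert series vanishes to order at least $d$ at the identity. The Taylor term of degree $d$ is the sum of the multidegrees of the components of codimension $d$, counted with multiplicities.

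The group $Z^0$ acts on $N$ by module automorphisms. Decomposing $N$ under it and applying this fact to a maximal torus, we get
\begin{equation}\label{lead}
P_N(e^Y,e^{-s})=\sum_Cm_C(Y_0)\,p_C(Y_1,s)+O\big((|Y_1|+|s|)^{d+1}\big).
\end{equation}
Here $C$ runs over the components of $\cN(V)$, and $p_C$ is an invariant homogeneous polynomial of degree $d$ that does not depend on $N$. The function $m_C$ is smooth, and it is the multiplicity of $N$ along $C$ when $Z$ acts trivially.

Let $\psi\in C_c^\infty(\R)$ equal $1$ near $0$, and put $\varphi_\epsilon(e^Y)=\varphi(e^Y)\psi(|Y_1|/\epsilon)$. By the support property, $E^{(j)}(\varphi)=E^{(j)}(\varphi_\epsilon)$ for $j\le0$. Each term of $E_s(\varphi_\epsilon)$ has the form
\[
I(s,\epsilon)=\int_{\fz\times(\fl_1\cap\fl_\fa)}\frac{Q(Y_0,Y_1,s)\,\psi(|Y_1|/\epsilon)}{\det(s-Y_1|V_\fa)}\,dY,
\]
where we take $\fa=0$ for the term $\ch_rN$. The function $Q$ is smooth, and by \eqref{lead} it vanishes to order $d-\dim\fa$ in $(Y_1,s)$. The family $\det(s-Y_1|V_\fa)^{-1}$ has an expansion, by Lemma \ref{exp} and homogeneity. A change of variables gives
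\[
I(\epsilon s,\epsilon)=\epsilon^\mu\int\frac{Q_\epsilon(Y_0,Y_1,s)\,\psi(|Y_1|)}{\det(s-Y_1|V_\fa)}\,dY,\qquad
Q_\epsilon=\epsilon^{\dim\fa-d}\,Q(Y_0,\epsilon Y_1,\epsilon s),
\]
where
\[
\mu=\dim(\fl_1\cap\fl_\fa)-\dim V_\fa+d-\dim\fa=\dim\fl_1-\dim V+d=\dim(\fl_1\cap\fl_\fc)\ge0 .
\]
As $\epsilon\to0$, $Q_\epsilon$ converges in $C^\infty$ to the leading Taylor term of $Q$. So the coefficient of $s^j$ in $I(s,\epsilon)$ is $\epsilon^{\mu-j}(c_j+o(1))$, with $c_j$ linear in this leading term. Letting $\epsilon\to0$, we find $E^{(j)}(\varphi)=0$ for $j<0$, and
\begin{equation}\label{Lambda}
E^{(0)}(\varphi)=\sum_C\Lambda_C\int_\fz m_C(Y_0)\,\varphi(e^{Y_0})\,j_\fz(Y_0)\,dY_0 .
\end{equation}
Here $j_\fz$ is the Jacobian of the exponential map of $Z$, and the constants $\Lambda_C$ depend neither on $N$ nor on $\varphi$.

\smallskip\noindent\emph{Vanishing of the constants.}
Take for $N$ the coordinate ring of $C$, and for $\varphi$ a product of functions of $|Y_0|$ and $|Y_1|$. Then $E_s(\varphi)$ depends only on $C$, on the image of $L$ in $\mathrm O(V)$, and on the average of $\varphi$ over $Z$. By (K3) and transport of structure, all the $\Lambda_C$ are equal.

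Now take $N=\Sym(V)/(\Sym(V)^L_+)$, so that $P_N=\prod_{i=1}^d(1-r^{d_i})$. Then $P_{N,\fa}=0$ for $\dim\fa<d$, while $P_{N,\fc}=|W(\fc)|$ and $V_\fc=0$. Hence $\sum J_\fa=\int_{L_\fc}\varphi$, which equals $\langle\ch_1N,\varphi\rangle$ by (K2). So $E^{(0)}=0$ for this module. Its multiplicities $m_C$ are positive, and \eqref{Lambda} forces $\Lambda_C=0$.
\end{proof}

\section{Euler-Poincar\'e characteristic and elliptic integrals}

\subsection{Characters on elliptic elements}
Filter a Harish-Chandra module by $X_n=U_n(\g)X_0$, where $X_0$ is a finite dimensional $K$-stable generating subspace. Since $X$ is finite under the center of $U(\g)$, the module $\gr X$ is nilpotent for $(K,\p)$. We write $P_X$ and $P_{X,\fa}$ for its polynomials.

Let $K_\el=\{k\in K:\det(1-k|\p)\ne0\}$, and let $G_\el$ be the set of its conjugates. An element of $G_\el$ has a unique fixed point in $G/K$. So conjugation is a diffeomorphism from $G\times_KK_\el$ onto the open set $G_\el$, with Jacobian $\det(1-k|\p)$.

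Let $\pi$ be a Hilbert globalization of $X$. For $\alpha\in C_c^\infty(G)$ and $\psi\in C_c^\infty(K_\el)$ we have
\[
\tr\int_G\alpha(g)\,\pi(g)\pi(\psi)\pi(g)^{-1}dg=\Big(\int_G\alpha\Big)\tr\pi(\psi).
\]
Thus, as Harish-Chandra observed, the distribution character $\Theta_X$ restricts on $K_\el$ to the $K$-character $\ch_1\gr X$. It is therefore given on $G_\el$ by an analytic function $\theta_X$, and
\begin{equation}\label{char}
\theta_X(k)\det(1-k|\p)=P_X(k,1)\qquad(k\in K_\el).
\end{equation}

\begin{lemma}\label{jac}
Let $\fa\subset\p$ be abelian and $k\in K_\fa$. Then $P_{X,\fa}(k)=\theta_{X,\fa}(k)\det(1-k|\p_\fa)$ if this determinant is nonzero, and $P_{X,\fa}(k)=0$ otherwise.
\end{lemma}

\begin{proof}
The second assertion is Lemma \ref{div}. The $H_i(\fn,X)$ are Harish-Chandra modules for $Z_G(\fa)$, by \cite[Proposition 2.24]{HS} applied to $G^0$. Hence they are also Harish-Chandra modules for $M=K_\fa\exp\p_\fa$.

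Filter the standard complex by the subspaces $\bigwedge^i\fn\otimes X_{n-i}$. The projection $\g\to\p$ maps $\fn$ isomorphically onto $(\fa\oplus\p_\fa)^\perp$. So the graded complex is the Koszul complex computing $\gr X|_{\fa\oplus\p_\fa}$, whose homology has finite $K_\fa$-multiplicities. The spectral sequence preserves the Euler characteristic of each isotypic component. By \eqref{res}, the $K_\fa$-character of $\sum(-1)^iH_i(\fn,X)$ is
\[
\lim_{r\to1}\frac{P_X(k,r)}{(1-r)^{\dim\fa}\det(1-rk|\p_\fa)}.
\]
On the elliptic set of $M$ this $K_\fa$-character equals $\theta_{X,\fa}$, by the discussion above.
\end{proof}

\subsection{The formula}
The groups $\Ext^i_{\h,L}(X,F)$ are dual to the homology of the complex $(\bigwedge^i(\p\cap\h)\otimes X\otimes F^*)^L$. Filter it in the same way. Since $\p\cap\h$ is the orthogonal complement of $V$ in $\p$, the homology of the graded complex consists of the $L$-invariants in the terms of $N\otimes F^*$, where $N=\gr X|_V$. These terms are nilpotent modules for $(L,V)$. Their invariants are finitely generated over $\Sym(V)^L$ and killed by a power of $\Sym(V)^L_+$, hence finite dimensional.

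The filtration is exhaustive and bounded below. So the $\Ext$ groups are finite dimensional, and
\[
\EP_H(X,F)=\langle\ch_1N,\chi_{F^*}\rangle .
\]
By \eqref{res}, $P_N$ is the restriction of $P_X$ to $L$. Proposition \ref{key}, Lemma \ref{jac} and the decomposition $\p_\fa=(\p_\fa\cap\h)\oplus V_\fa$ now give our main result.

\begin{thm}\label{main}
Let $(G,H)$ be any symmetric pair, $X$ a Harish-Chandra module and $F$ a finite dimensional $(\h,L)$-module. Then the groups $\Ext^i_{\h,L}(X,F)$ are finite dimensional, each principal value in \eqref{formula} exists, and \eqref{formula} holds.
\end{thm}

\begin{rmk}\label{abs}
We have $|1-rz|^2\ge r|1-z|^2$ for $|z|=1$, so the inserted factor stays bounded. The principal value is therefore the ordinary integral whenever that integral converges absolutely.

Suppose that $G$ is in the Harish-Chandra class, $x\in L_\fa$ is regular in $Z_G(\fa)$, and $v\in\fa$ defines $\fn$. The Hecht-Schmid character formula \cite[Theorem 3.6]{HS} then gives
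\[
\theta_{X,\fa}(x)=\lim_{\epsilon\to0^+}\theta_X(xe^{\epsilon v})\det(1-xe^{\epsilon v}|\fn).
\]
So the terms with $\fa\neq0$ involve leading germs of $\theta_X$, as predicted in \cite{P,W1}.
\end{rmk}

\begin{rmk}
Let $G=\mathbf H(\C)$ and $H=\mathbf H(\R)$, with $\mathbf H$ connected reductive. Then $L_\fa^\el$ is empty unless $i\fa$ is the Lie algebra of a compact Cartan subgroup $T$ of $H$. If such a $T$ exists, we find
\[
\EP_H(X,F)=\frac1{|W(H,T)|}\int_T\theta_X(t)\chi_F(t^{-1})\det(1-t|\h/\mathfrak t)\,dt,
\]
which is the real analogue of the formula of \cite{BP}. Otherwise $\EP_H=0$.
\end{rmk}

\section{Dirac index, elliptic pairing and Euler-Poincar\'e functions}

\subsection{The three pairings}
Let $S$ be an irreducible module for the Clifford algebra of $\p$, and let $\rho:\mathrm{Spin}(\p)\to\mathrm{SO}(\p)$ be the covering map. The compact group
\[
K^\sharp=\{(k,g,\varepsilon)\in K\times\mathrm{Spin}(\p)\times\{\pm1\}:\Ad(k)|_\p=\varepsilon\rho(g)\}
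\]
acts on $X\otimes S$. Its subset $K^-$, defined by $\varepsilon=-1$, anticommutes with the Dirac operator $D$. It is a double cover of a union of components of $K$ containing $K_\el$, and we give it the invariant measure with image $dk$. On $K^-$ we have $c\,|\chi_S(g)|^2=\det(1-k|\p)$, where $c=1$ if $\dim\p$ is even and $c=2$ otherwise.

By Parthasarathy's formula, $D^2$ is, up to a constant, the difference of the Casimir operators of the diagonal $\fk$ and of $\g$. So $X\otimes S$ is a direct sum of finite dimensional generalized eigenspaces of $D^2$. Adapting \cite{BPT,PS}, we define the \emph{Dirac index} $I_X(\kappa)$, for $\kappa\in K^-$, as the trace of $\kappa$ on the generalized kernel of $D$. We put
\[
\langle X,Y\rangle_{\rm Dir}=c\int_{K^-}I_X(\kappa^{-1})I_Y(\kappa)\,d\kappa .
\]
In the setting of \cite{R}, a lift of $-1\in\mathrm{SO}(\p)$ acts on the two half-spin modules by opposite scalars of modulus one. So this is the Dirac pairing defined there.

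The trace of $\kappa$ vanishes on every generalized eigenspace where $D$ is invertible. Hence $I_X=\chi_S\cdot\ch_1\gr X$ as distributions on $K^-$. Thus $I_X=\theta_X\chi_S$ above $K_\el$, and $I_X=0$ on the components where $\det(1-k|\p)$ vanishes identically. It follows that the integrand of $\langle X,Y\rangle_\el$ is bounded, and that $\langle X,Y\rangle_\el=\langle X,Y\rangle_{\rm Dir}$.

Apply Theorem \ref{main} to the diagonal in $G\times G$, the module $X\boxtimes Y^\vee$ and $F=\C$. If $(v,-v)\in\fa$ is nonzero, then $L_\fa$ fixes $(v,v)\in\p_\fa$. So only $\fa=0$ contributes. Together with Remark \ref{abs}, this proves the following.

\begin{thm}
The identities \eqref{three} hold for every $G$ and all Harish-Chandra modules $X,Y$.
\end{thm}

In particular, let $\alpha$ be an automorphism of finite order of $G$ commuting with the Cartan involution, and let $X,Y$ be modules for $G\rtimes\langle\alpha\rangle$. Twisting $Y$ by the characters of $\langle\alpha\rangle$ and using Fourier inversion, we get
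\[
\sum_i(-1)^i\tr\big(\alpha|\Ext^i_{\g,K}(X,Y)\big)=\int_K\theta_X((k\alpha)^{-1})\,\theta_Y(k\alpha)\det(1-k\alpha|\p)\,dk .
\]

\subsection{Euler-Poincar\'e functions and their orbital integrals}\label{EPf}
Let $\Phi(f,x)$ denote the orbital integral of $f$ at $x$. For $x\in G_\el$ we normalize it as $\int_Gf(gxg^{-1})\,dg$.

\begin{thm}
For every Harish-Chandra module $X$ there is a bi-$K$-finite $f_X\in C_c^\infty(G)$ with $\Theta_Y(f_X)=\EP(X,Y)$ for all $Y$. It satisfies $\Phi(f_X,x)=\theta_X(x^{-1})$ for $x\in G_\el$, and $\Phi(f_X,x)=0$ for regular semisimple $x\notin G_\el$.
\end{thm}

\begin{proof}
By additivity we may take $X$ and $Y$ irreducible. A minimal graded free resolution of $\gr X$ lifts to a finite projective resolution $R_i=U(\g)\otimes_{U(\fk)}E_i$ of $X$. The $E_i$ are finite dimensional $K$-modules with $\sum(-1)^i\chi_{E_i}=P_X(\cdot,1)$.

Applying $\Hom_{\g,K}(-,C^\infty(G))$ gives a complex of invariant differential operators $\partial$ between the bundles $G\times_KE_i^*$. Let $\Delta$ be a large constant minus the Casimir element. It is a positive operator of Laplace type on these bundles, and it acts on $X$ and $Y$ by scalars $\lambda_X^2\neq0$ and $\lambda_Y^2$. By projectivity, $\Delta-\lambda_X^2$ is null-homotopic on $R_\bullet$. So $\Delta-\lambda_X^2=\partial h+h\partial$ for invariant differential operators $h$, and $\EP(X,Y)=0$ unless $\lambda_Y^2=\lambda_X^2$.

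Let $\phi$ be even, with $\hat\phi\in C_c^\infty(\R)$ and $\phi(\lambda_X)=1$. By finite propagation speed, $\phi(\sqrt\Delta)$ is right convolution by smooth compactly supported kernels $\kappa_i:G\to\mathrm{End}(E_i^*)$. It acts on any section of eigenvalue $\lambda^2$ by $\phi(\lambda)$. Put $f_X=f_\phi=\sum(-1)^i\tr\kappa_i$. Applying the operator to matrix coefficients of $Y$ gives
\[
\Theta_Y(f_\phi)=\phi(\lambda_Y)\sum(-1)^i\dim\Hom_K(E_i,Y)=\phi(\lambda_Y)\EP(X,Y)=\EP(X,Y).
\]

Two choices of $\phi$ differ by $(\lambda^2-\lambda_X^2)\eta(\lambda)$, with $\eta$ even and $\hat\eta\in C_c^\infty(\R)$. The two operators then differ by the supercommutator of $\partial$ and $h\,\eta(\sqrt\Delta)$. Every invariant distribution vanishes on the supertrace of the kernel of such a supercommutator. Hence the orbital integrals of $f_\phi$ do not depend on $\phi$.

Take $\phi(0)\neq0$, replace $\phi$ by $\phi(\epsilon\lambda)/\phi(\epsilon\lambda_X)$, and let $\epsilon\to0$. The supports shrink to $K$, and the functions converge as distributions to the measure $P_X(k^{-1},1)\,dk$. So $\Phi(f_X,x)=0$ if $x$ is semisimple and not conjugate into $K$, because the class of $x$ is closed. A regular $x\in K\setminus K_\el$ is a limit of the elements $xe^v$ with $0\ne v\in\p^x$. By continuity of regular orbital integrals, $\Phi(f_X,x)=0$ there too.

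Finally, an invariant $\psi\in C_c^\infty(K_\el)$ extends to a smooth invariant function on $G$ supported in $G_\el$. Integrating against it and letting $\epsilon\to0$, we get
\[
\int_K\Phi(f_X,k)\,\psi(k)\det(1-k|\p)\,dk=\int_KP_X(k^{-1},1)\,\psi(k)\,dk .
\]
The result follows from \eqref{char}.
\end{proof}

\section{Smooth representations}

From now on $G$ is the group of real points of a connected reductive algebraic group, and $\sigma$ is algebraic. By the Casselman-Wallach theorem \cite{Wa}, $X$ has a unique smooth Fr\'echet globalization $X^\infty$ of moderate growth, and $X\mapsto X^\infty$ is exact. Let $X^{-\infty}\subset X^*$ be its continuous dual, and put $\Ext_H^i(X^\infty,F)=H^i(\h,L;X^{-\infty}\otimes F)$.

\begin{thm}\label{comp}
The restriction map $\Ext^i_H(X^\infty,F)\to\Ext^i_{\h,L}(X,F)$ is bijective for all $i$, $X$ and $F$. In particular, \eqref{formula} computes $\sum(-1)^i\dim\Ext^i_H(X^\infty,F)$.
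\end{thm}

Let $R=U(\g)\otimes_{U(\fk)}\C$. Its endomorphism ring is the algebra $\mathbb D$ of invariant differential operators on $G/K$, and $R$ is free over $\mathbb D$ by (K2). Fix a maximal ideal $\fm\subset\mathbb D$, with generators $z_i$ whose symbols freely generate $\Sym(\p)^K$. Write $\Kos$ for the Koszul complex of the $z_i$, and put $X_\fm=R/\fm R$. Let $\cS$ be the space of functions on $G/K$ all of whose derivatives decrease faster than every exponential, and let $\cS'$ be its dual.

\begin{lemma}\label{resol}
$\Kos(\cS')$ is a resolution of $X_\fm^{-\infty}$.
\end{lemma}

\begin{proof}
Here $\fc$ is maximal abelian in $\p$ and $W$ is its Weyl group. Let $\pi_\lambda$ be the spherical principal series on $C^\infty(K/K_\fc)$, and let $A(w,\lambda):\pi_\lambda\to\pi_{w\lambda}$ be the intertwining operator fixing $1$. Let $\mathcal O$ be the space of entire functions on $\fc_\C^*$ that decrease rapidly on each strip $|\mathrm{Re}\,\lambda|\le C$, and put $\mathcal Z=\mathcal O\,\hat\otimes\,C^\infty(K/K_\fc)$. We use two known facts.

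First, $f\mapsto\pi_\lambda(f)1$ identifies $\cS$ topologically with the space of $\psi\in\mathcal Z$ such that $\psi(w\lambda)=A(w,\lambda)\psi(\lambda)$. This is the intersection over $p>0$ of Eguchi's isomorphisms for the $L^p$ Schwartz spaces \cite{E}, combined with the ordinary Fourier transform on the Euclidean factor of $G/K$. The ideal $\fm$ acts on $\cS$ by transposition. It becomes the ideal of invariant polynomials vanishing at a point $\nu$, which we take with dominant real part.

Second, let $e(\lambda)$ be the reciprocal of the product of Gamma functions in the denominator of the $c$-function. It does not vanish when $\mathrm{Re}\,\lambda$ is dominant. The operator $e(\lambda)A(w,\lambda)$ is entire. On each strip it loses a bounded number of derivatives and has norm $O(e^{C|\lambda|})$. Indeed $A(w,\lambda)$ is a product of rank one operators, whose eigenvalues are explicit quotients of Gamma functions \cite[Chapter III, \S11]{He}, and Stirling's formula applies.

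Division by one coordinate at a time shows that the Koszul complex of any point of $\fc_\C^*$, with coefficients in $\mathcal O$, resolves $\C$. The polynomial ring is free over its $W$-invariants. Hence $\Kos(\mathcal O)$ resolves the finite dimensional space $\C[\fc^*]/(\fm)$. By nuclearity, $\Kos(\mathcal Z)$ has homology only in degree $0$, and this homology is Hausdorff. The same division works in the algebra $\mathcal O_1$ of entire functions of polynomial growth on strips, and gives $\mathcal O_1^W/\fm\mathcal O_1^W=\C$.

Put $m(\lambda)=q(\lambda)e(\lambda)\exp B(\lambda,\lambda)$, where the polynomial $q$ vanishes on $W\nu\setminus\{\nu\}$. Normalize $q$ so that $\bar m(\lambda)=\sum_wm(w\lambda)$ equals $1$ at $\nu$. The formula
\[
\Pi\psi(\lambda)=\sum_wm(w\lambda)\,A(w^{-1},w\lambda)\,\psi(w\lambda)
\]
defines a $\mathbb D$-linear map $\mathcal Z\to\cS$. On $\cS$ it is multiplication by $\bar m\in1+\fm\mathcal O_1^W$, which is homotopic to the identity of $\Kos(\cS)$. So the homology of $\Kos(\cS)$ injects continuously into that of $\Kos(\mathcal Z)$. It is therefore concentrated in degree $0$, where it is a smooth Fr\'echet representation of moderate growth.

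The $K$-finite dual of this representation consists of $K$-finite eigenfunctions. Such functions are analytic, so Taylor expansion embeds them in $X_\fm^\vee$, and matrix coefficients show that every element of $X_\fm^\vee$ is attained. Thus the representation is $X_\fm^\infty$, and the lemma follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Take first $X=X_\fm$. Let $o\in G/K$ be the base point. Let $\cC\subset\cS'$ consist of the smooth functions whose covariant derivatives are all $O(e^{C\,\mathrm{dist}(o,\cdot)})$ for a common $C$. With $\Delta$ and $\phi$ as in \S\ref{EPf}, the operator $\phi(\sqrt\Delta)$ maps $\cS'$ to $\cC$. Moreover $1-\phi(\sqrt\Delta)$ is the product of $\Delta-\lambda_X^2\in\fm$ and an invariant operator with compactly supported kernel. So $\Kos(\cC)\subset\Kos(\cS')$ is a $G$-equivariant homotopy equivalence.

Write $\Gamma(E)$ for the total $(\h,L)$-cochain complex of $E\otimes F$. Taylor expansion at $o$ gives a commutative diagram
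\[
\begin{array}{ccccc}
\Gamma(X^{-\infty})&\longrightarrow&\Gamma(\Kos\cC)&\longleftarrow&\Kos\big((\cC\otimes F)^H\big)\\
\downarrow&&\downarrow&&\downarrow\\
\Gamma(X^*)&\longrightarrow&\Gamma(\Kos R^*)&\longleftarrow&\Kos\big(\Hom_{\h,L}(R,F)\big).
\end{array}
\]
The left horizontal arrows are quasi-isomorphisms, by Lemma \ref{resol} and the freeness of $R$. So is the lower right arrow, since $R\simeq U(\h)\otimes_{U(\fl)}\Sym(V)$ is projective over $(\h,L)$. For the upper right arrow, note that $H$ acts properly on $G/K$. By \cite{CS}, $\cS\otimes F^*$ is then relatively projective, so its $(\h,L)$-homology is Hausdorff and concentrated in degree $0$. By duality this arrow is a quasi-isomorphism with $\cS'$ in place of $\cC$, and hence with $\cC$.

Since $G/K=H\times_LV$, Borel's lemma shows that the right vertical arrow is onto. Its kernel is $\Kos(\mathcal F)$, where $\mathcal F\subset(\cC\otimes F)^H$ consists of the functions vanishing to infinite order on $Ho$. This complex is acyclic by Proposition \ref{flat} below. The theorem follows for $X_\fm$ and every $F$.

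It follows by extensions for $R/IR$, where $I\subset\mathbb D$ has finite codimension. Changing $F$, we get it for $(R/IR)\otimes E$, where $E$ is any finite dimensional representation of $G$. Every $X$ is a quotient of such a module. To see this, choose $E$ with a $K$-map $E\to X$ whose image generates $X$; the corresponding map $R\to X\otimes E^*$ factors through some $R/IR$.

Let $Q^i(X)$ be the cohomology of the cone of the comparison map, and let $X'$ be the kernel of such a surjection onto $X$. By exactness of globalization, $Q^i(X)\simeq Q^{i-1}(X')$. Since $Q^i=0$ for $i<-1$, all the $Q^i$ vanish.
\end{proof}

\section{Appendix: a weighted estimate}

\begin{prop}\label{flat}
The complex $\Kos(\mathcal F)$ is acyclic.
\end{prop}

\begin{proof}
Acyclicity of a Koszul complex is unchanged when the $z_i$ are replaced by powers. So we may assume that they all have order $m$, and we write $\bar z_i$ for their symbols. Embed $G$ in $\mathrm{GL}_n(\R)$ so that the Cartan involution is the inverse transpose and $\sigma$ is conjugation by an orthogonal matrix. Take the trace form for $B$.

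\smallskip\noindent\emph{Charts.}
Put $u(go)=\|y-{}^ty^{-1}\|^2$, where $y=\sigma(g)^{-1}g$. This function is $H$-invariant, its covariant derivatives are $O(1+u)$, and $u(e^vo)=4\tr\sinh^2(2v)$ for $v\in V$. On $\Omega=(G/K)\setminus Ho$ put $\delta=(u/(1+u))^{1/2}$, which is comparable to $\min(1,|v|)$. Multiply the metric of $\Omega$ by $\delta^{-2}$.

We use the charts $x\mapsto e^v\exp(\delta x)o$ and their $H$-translates. Here $x$ runs over a small fixed ball of $\p$, and $\delta$ is evaluated at the center. \emph{Bounded} will mean bounded with all derivatives, uniformly in these charts. Give $\Omega\times F$ an $H$-invariant Hermitian metric that is bounded with bounded inverse. One is obtained by pulling back along the nearest point projection to $Ho$, which is $1$-Lipschitz, and smoothing by convolution.

The form $d\log u$ is bounded. Its value at the center of a chart is $w=8\delta u^{-1}\mathrm{pr}(\sinh4v)$, where $\mathrm{pr}$ is the equivariant projection onto $\g$. Pairing with $v$ shows that $|w|\ge c>0$. In an eigenbasis of $v$, the identity
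\[
\sinh4a-\sinh4b=(\cosh4a+\cosh4b)\tanh2(a-b)
\]
gives $|[w,\xi]|\le C\delta^{-1}|\tanh(\ad v)\xi|$ for $\xi\in\p$.

Let $(Z_j)$ be the union of a basis of $\fl$ and a basis of $\p\cap\h$. Let $T_j$ be the vector field generated by $\cosh(\ad v)^{-1}Z_j\in\h$, multiplied by the constant $\delta$ when $Z_j\in\p$. Since
\[
\Ad(e^{-v})\cosh(\ad v)^{-1}Z_j=(1-\tanh\ad v)Z_j,
\]
the fields $T_j$ are bounded. Their values at the center are $-\delta^{-1}\tanh(\ad v)Z_j$ for $Z_j\in\fl$, and $Z_j$ for $Z_j\in\p$. They act on equivariant functions by bounded matrices. The operator $\delta^{-1}\tanh(\ad v)$ is bounded and maps $V$ to $\fl$. Hence $|[w,\xi]|\le C\sum|\xi(T_j)|$.

If $\xi,\eta\in\p$ commute and all $\bar z_i(i\xi+\eta)$ vanish, then $\xi=\eta=0$ by (K1). By homogeneity,
\[
\sum_i|\bar z_i(i\xi+\eta)|^2+|[\xi,\eta]|^m\ge c(|\xi|+|\eta|)^{2m}.
\]
Taking $\eta=\tau w$ and using Young's inequality, we obtain
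\begin{equation}\label{ell}
\sum_i|\bar z_i(i\xi+\tau w)|^2+\sum_j|\xi(T_j)|^{2m}\ge c(|\xi|+\tau)^{2m}\qquad(\xi\in\p,\ \tau\ge0).
\end{equation}

\smallskip\noindent\emph{The estimate.}
For $a,b\ge1$ put $\omega=u^{-a}(1+u)^{a-b}$. Then $d\log\omega=-\tau\,d\log u$, where $\tau=(a+bu)/(1+u)\ge\min(a,b)$. The form $d\log\tau$ is bounded uniformly in $a$ and $b$. Let $\mathcal H^k$ be the Sobolev spaces of equivariant functions on $\Omega$, with integration over $H\backslash\Omega$. Let $\mathcal K_{a,b}$ be the Koszul complex whose cochains of degree $j$ have components in $\delta^{-mj}\omega^{-1}\mathcal H^\infty$.

Multiplying by the weights, we transport its differential to an operator $\partial$ on cochains with components in $\mathcal H^\infty$. In each chart, $\partial$ has order $m$ with parameter $\tau$, and its coefficients are bounded uniformly in $a,b$. At the center, the principal symbol with parameter of $\Box=\partial\partial^*+\partial^*\partial$ is the first sum in \eqref{ell}. Write $\|f\|_\tau^2=\sum_{k\le m}\|\tau^{m-k}\nabla^kf\|^2$. For large $\min(a,b)$, G\aa rding's inequality with parameter gives
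\[
\|\chi f\|_\tau^2\le C\Big(\|\partial(\chi f)\|^2+\|\partial^*(\chi f)\|^2+\sum_j\|T_j^m(\chi f)\|^2\Big),
\]
where $\chi$ is a fixed cutoff supported near the center, and $C$ is uniform.

Let $f$ be equivariant and compactly supported modulo $H$. Then $T_j^m(\chi f)$, $[\partial,\chi]f$ and $[\partial^*,\chi]f$ are $O(\tau^{-1})$ times the norm $\|f\|_\tau$ taken over the chart. Integrate the inequality over the centers in $H\backslash\Omega$. By Fubini's theorem on $H\backslash(\Omega\times\Omega)$, the integrated local norms are equivalent to the global ones. For $a,b\ge a_0$ the errors are absorbed, and $\|f\|_\tau^2\le C\langle\Box f,f\rangle$.

Such $f$ are dense in each $\mathcal H^k$, as one sees with cutoffs in $\log u$. So $\Box:\mathcal H^m\to\mathcal H^{-m}$ is bijective by the Lax-Milgram lemma. The operator $\Box+\sum T_j^{*m}T_j^m$ is uniformly elliptic near the centers of the charts, and the added term has order $0$ on equivariant functions. Interior estimates, integrated as above, show that $\Box$ is bijective on $\mathcal H^\infty$. It commutes with $\partial$, so $\partial^*\Box^{-1}$ is a contracting homotopy. Thus $\mathcal K_{a,b}$ is acyclic for $a,b\ge a_0$.

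\smallskip\noindent\emph{Passage to the limit.}
The inclusions $\mathcal K_{a+1,b}\subset\mathcal K_{a,b}$ of Fr\'echet complexes have dense image. By the Mittag-Leffler theorem there is an exact sequence
\[
0\to\bigcap_a\mathcal K_{a,b}\to\prod_a\mathcal K_{a,b}\to\prod_a\mathcal K_{a,b}\to0,
\]
where $a$ runs over the integers at least $a_0$. So the intersection is acyclic. The measure of the image of a chart in $H\backslash\Omega$ lies between constant multiples of two fixed powers of $u+u^{-1}$. Sobolev's lemma therefore gives $\Kos(\mathcal F)=\bigcup_b\bigcap_a\mathcal K_{a,b}$, which is an increasing union of acyclic complexes.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGKL} A. Aizenbud, D. Gourevitch, B. Kr\"otz, G. Liu, Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture, arXiv:1403.5917.
\bibitem{vBD} E. van den Ban, P. Delorme, Quelques propri\'et\'es des repr\'esentations sph\'eriques pour les espaces sym\'etriques r\'eductifs, \emph{J. Funct. Anal.} 80 (1988).
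\bibitem{BPT} D. Barbasch, P. Pand\v zi\'c, P. Trapa, Dirac index and twisted characters, arXiv:1606.05425.
\bibitem{BP} R. Beuzart-Plessis, On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad, \emph{Invent. Math.} 214 (2018).
\bibitem{BD} J.-L. Brylinski, P. Delorme, Vecteurs distributions $H$-invariants pour les s\'eries principales g\'en\'eralis\'ees d'espaces sym\'etriques r\'eductifs et prolongement m\'eromorphe d'int\'egrales d'Eisenstein, \emph{Invent. Math.} 109 (1992).
\bibitem{BO} U. Bunke, M. Olbrich, Cohomological properties of the canonical globalizations of Harish-Chandra modules, \emph{Ann. Global Anal. Geom.} 15 (1997).
\bibitem{CS} Y. Chen, B. Sun, Schwartz homologies of representations of almost linear Nash groups, \emph{J. Funct. Anal.} 280 (2021).
\bibitem{E} M. Eguchi, Asymptotic expansions of Eisenstein integrals and Fourier transform on symmetric spaces, \emph{J. Funct. Anal.} 34 (1979).
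\bibitem{Gr} F. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. 1673, 1997.
\bibitem{HS} H. Hecht, W. Schmid, Characters, asymptotics and $\fn$-homology of Harish-Chandra modules, \emph{Acta Math.} 151 (1983).
\bibitem{He} S. Helgason, \emph{Geometric analysis on symmetric spaces}, 2nd ed., Amer. Math. Soc., 2008.
\bibitem{HMS} J.-S. Huang, D. Mili\v ci\'c, B. Sun, Kazhdan's orthogonality conjecture for real reductive groups, arXiv:1509.01755.
\bibitem{Ki} M. Kitagawa, Family of $\mathcal D$-modules and representations with a boundedness property, arXiv:2109.05556.
\bibitem{KR} B. Kostant, S. Rallis, Orbits and representations associated with symmetric spaces, \emph{Amer. J. Math.} 93 (1971).
\bibitem{La} J.-P. Labesse, Pseudo-coefficients tr\`es cuspidaux et $K$-th\'eorie, \emph{Math. Ann.} 291 (1991).
\bibitem{Li} W.-W. Li, Higher localization and higher branching laws, arXiv:2207.08994.
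\bibitem{MS} E. Miller, B. Sturmfels, \emph{Combinatorial commutative algebra}, Springer, 2005.
\bibitem{PS} P. Pand\v zi\'c, P. Somberg, Higher Dirac cohomology of modules with generalized infinitesimal character, \emph{Transform. Groups} 21 (2016).
\bibitem{P} D. Prasad, Ext-analogues of branching laws, arXiv:1306.2729.
\bibitem{R} D. Renard, Euler-Poincar\'e pairing, Dirac index and elliptic pairing for Harish-Chandra modules, arXiv:1409.4166.
\bibitem{SS} P. Schneider, U. Stuhler, Representation theory and sheaves on the Bruhat-Tits building, \emph{Publ. Math. IH\'ES} 85 (1997).
\bibitem{V} D. Vogan, Associated varieties and unipotent representations, in \emph{Harmonic analysis on reductive groups}, Birkh\"auser, 1991.
\bibitem{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem{W1} C. Wan, On a multiplicity formula for spherical varieties, \emph{J. Eur. Math. Soc.} 24 (2022).
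\bibitem{W2} C. Wan, A multiplicity formula of $K$-types, arXiv:2110.10744.
\bibitem{XY} J. Xiao, J. Yu, A proof of Casselman's comparison conjecture, arXiv:2611.25367.
\end{thebibliography}
\end{document}
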